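# The complete Fisher–Hartwig expansion of truncated Wiener–Hopf and Toeplitz determinants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain, to all orders, the asymptotic expansion of truncated Wiener–Hopf and Toeplitz determinants whose symbols have finitely many Fisher–Hartwig singularities. The exponents are arbitrary complex numbers, apart from the poles of the symbol. The expansion is the sum of a single power series over all Fisher–Hartwig representations, and its coefficients are given explicitly in terms of Schur functions. This proves Kozlowski's generalization of the Basor–Tracy conjecture. For integrable singularities with jump exponents $|\Re\delta_k|\le 1/2$, the leading asymptotics holds as soon as the regular part lies in $H^s$ for some $s>1/2$.

## 1 Introduction

The strong Szegő theorem describes large Toeplitz determinants with a regular, non-vanishing symbol. Fisher and Hartwig [14] predicted how it changes when the symbol has finitely many singularities, each combining a power law $|\xi-a_k|^{-2\gamma_k}$ with a jump of exponent $\delta_k$. After work of Widom, Basor, Böttcher and Silbermann, their formula was proved by Ehrhardt [13], who also allowed non-integrable singularities. The symbol determines the $\delta_k$ only up to integer shifts of zero sum. Basor and Tracy [2] conjectured that representations giving terms of equal size must be added. This was proved by Deift, Its and Krasovsky [11], who also treated regular parts of finite smoothness [12]. Bounds for a wider class of symbols were recently obtained in [10].

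For truncated Wiener–Hopf operators the analogous formula was conjectured by Böttcher [7]. It was established for pure jumps in [9] and for one pure singularity in [3]. The most general result is due to Kozlowski [20]. It gives the leading term when the regular part is holomorphic, $\Re\gamma_k<1/4$ and $|\Re\delta_k|<1/2$, with relative error $O(x^{\rho-1})$, where $\rho=2\max|\Re\delta_k|$.

Kozlowski also conjectured [20, Conjecture 7.1] that the *whole* asymptotic series of a Toeplitz determinant is a sum of one non-oscillating series over all representations, and suggested the same for Wiener–Hopf operators. For the sine kernel this periodicity was conjectured and checked to high order in [18, 19]. The related Fourier structure of the Painlevé V tau function at infinity has been derived by degenerating conformal blocks [22]. We prove the conjecture in both settings.

Write $\hat f(t)=\frac1{2\pi}\int f(\xi)e^{-it\xi}d\xi$ and $f_\pm(\xi)=\int_{\pm t>0}\hat f(t)e^{it\xi}dt$, and let $\|f\|_{H^s}^2=\int(1+|t|)^{2s}|\hat f|^2$. For distinct real $a_1,\dots,a_n$ consider

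$$
\sigma(\xi)=e^{V(\xi)}\prod_{k=1}^n\Big(\frac{\xi-a_k+i}{\xi-a_k+i0}\Big)^{\nu_k}\Big(\frac{\xi-a_k-i}{\xi-a_k-i0}\Big)^{\bar\nu_k},\qquad \nu_k=\gamma_k-\delta_k,\quad \bar\nu_k=\gamma_k+\delta_k. \tag{1.1}
$$

The bar is not complex conjugation, which we denote by $*$. The exponents range over

$$\Omega=\{(\nu,\bar\nu)\in\mathbb C^{2n}:\ 2\gamma_k\notin\{1,2,3,\dots\}\text{ for all }k\}.$$

If $\Re\gamma_k\ge1/2$, then $\sigma$ is the distribution obtained by analytic continuation in $\gamma_k$. Its order is at most $r$, the least integer $r\ge0$ with $2\Re\gamma_k<r+1$ for all $k$.

Let $K$ act on $L^2(0,x)$ with kernel $\widehat{\sigma-1}(t-t')$. It is Hilbert–Schmidt, and we put $D_x=\det_2(I+K)$. With $a_{kl}=a_k-a_l$ and $G$ the Barnes function, define

$$
\log\mathcal G=\int(\log\sigma+1-\sigma)\frac{d\xi}{2\pi},\qquad \log E[V]=\int_{t>0}t\,\hat V(t)\hat V(-t)\,dt,
$$

$$
\theta=\sum_k\nu_k\bar\nu_k,\qquad \mathsf B_k=\frac{G(1-\nu_k)G(1-\bar\nu_k)}{G(1-2\gamma_k)},
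$$

$$
\mathcal C=E[V]\prod_k\frac{\mathsf B_k}{2^{\nu_k\bar\nu_k}}\,e^{\bar\nu_k[V_+(a_k)-V_+(a_k+i)]+\nu_k[V_-(a_k)-V_-(a_k-i)]}\prod_{k\ne l}\Big(\frac{(a_{kl}+i)^2}{a_{kl}(a_{kl}+2i)}\Big)^{\bar\nu_k\nu_l}. \tag{1.2}
$$

Section 2.2 defines explicit coefficients $c_0=1,c_1,c_2,\dots$. They are polynomials in the exponents and in the derivatives of $V_\pm$ at the $a_k$.

For $m\in\mathcal Z=\{m\in\mathbb Z^n:\sum m_k=0\}$, the same symbol has the representation with exponents $(\gamma,\delta+m)$ and regular part

$$V^m=V+\sum_k m_k\log\frac{\xi-a_k+i}{\xi-a_k-i},$$

where the branch is continuous and vanishes at infinity. This change multiplies $\mathcal G^x$ by $e^{ix\,m\cdot a}$. Let $\theta_m$, $\mathcal C_m$, $c_{m,j}$ be the values of $\theta$, $\mathcal C$, $c_j$ for this representation. Thus $\theta_m=\sum_k[\gamma_k^2-(\delta_k+m_k)^2]$. Finally, set

$$
A_0=\sum_k\big[(\Re\gamma_k)^2+(\Im\delta_k)^2\big],\qquad A=\begin{cases}\Re\theta&\text{if all }|\Re\delta_k|\le1/2,\\ A_0&\text{otherwise.}\end{cases}
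$$

In both cases $\Re\theta_m\le A$ for all $m$.

**Theorem 1.1.** *Let $(\nu,\bar\nu)\in\Omega$ and $V\in H^s$ with $s>r+1/2$. For every $0<\tau<s-1/2$, as $x\to+\infty$,*

$$
D_x=\mathcal G^x\bigg\{\sum_{\substack{m\in\mathcal Z,\ j\ge0\\ \Re\theta_m-j>A-\tau}}e^{ix\,m\cdot a}\,\mathcal C_m\,c_{m,j}\,x^{\theta_m-j}+O(x^{A-\tau})\bigg\}. \tag{1.3}
$$

*In particular, if $V$ lies in every $H^s$, then in the sense of asymptotic series*

$$
D_x\sim\mathcal G^x\sum_{m\in\mathcal Z}e^{ix\,m\cdot a}\,\mathcal C_m\,x^{\theta_m}\Big(1+\sum_{j\ge1}c_{m,j}x^{-j}\Big).
$$

The sum in (1.3) is finite and involves only $j<\tau$, for which $c_{m,j}$ is defined. A regular part with non-zero winding number is also covered, since the winding can be absorbed into $\delta_1$. The Toeplitz version is Theorem 6.1.

**Corollary 1.2.**

(i) *If all $\Re\gamma_k<1/2$, all $|\Re\delta_k|<1/2$, and $V\in H^s$ with $s>1/2$, then for every $\tau<s-1/2$*
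$$D_x=\mathcal G^x\,\mathcal C\,x^{\theta}\big(1+O(x^{-\tau}+x^{-1}+x^{2\rho-2})\big).$$

(ii) *Suppose that some $\mathcal C_m\neq0$, and let $\theta_*=\max\{\Re\theta_m:\mathcal C_m\ne0\}$. If $s>\frac12+\max(r,A-\theta_*)$, then*
$$D_x=\mathcal G^x\Big\{\sum_{\Re\theta_m=\theta_*}e^{ix\,m\cdot a}\mathcal C_mx^{\theta_m}+o(x^{\theta_*})\Big\}.$$

For (i), note that $\mathcal C\ne0$ and that $\Re(\theta_m-\theta)\le-(1-\rho)\sum|m_k|\le2\rho-2$ for $m\neq0$. For (ii), take $\tau>A-\theta_*$.

Holomorphy and decay in a strip, as used in the proof in [20], put $V$ in every $H^s$. So (i) extends the theorem of [20] and improves its error term. The threshold $s>1/2$ cannot be lowered, since for $V\in H^{1/2}$ the values $V_\pm(a_k)$ need not exist. Part (ii) is the Wiener–Hopf analogue of the Basor–Tracy formula, with degenerate representations allowed.

The idea of the proof is to establish the expansion only for small imaginary exponents. A remainder that is $O(x^{-N})$ there, with $N$ arbitrary, and polynomially bounded elsewhere, is small everywhere by the two-constants theorem. Periodicity then follows from the uniqueness of asymptotic expansions.

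Several ingredients are borrowed. Regularizing the Borodin–Okounkov identity and fixing the constant by comparison with a Toeplitz determinant is the method of Basor and Widom [3]. Our model operator is the one behind the Whittaker kernel of Borodin and Olshanski [5], and its Schur moments are those of the $z$-measures [5, 6]. The expansion in minors is in the spirit of [15]. Continuation in the exponents by Vitali's theorem, truncation of $V$, and majorization by a positive symbol appear in [12].

Section 2 fixes notation and collects preliminary results. Section 3 proves a priori bounds, and Section 4 treats small exponents. Section 5 completes the proof, and Section 6 states the Toeplitz result. The appendix computes the moments of the model resolvent.

## 2 Notation and preliminary results

### 2.1 The line and the circle

Sections 2–5 treat two cases at once.

- **(WH)** $\xi\in\mathbb R$, $x>0$, $\varphi(y)=y/(1+y)$, $\mathfrak s(y)=y$, $\mathsf e(t)=e^{-t}$.
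- **(T)** $\xi\in\mathbb R/2\pi\mathbb Z$, $x\in\mathbb N$, $\varphi(y)=1-e^{-y}$, $\mathfrak s(y)=2\sinh(y/2)$, $\mathsf e(t)=0$. Integrals over $t$ are sums over integers, $a_k\in[0,2\pi)$, and $|\xi|$ is the distance to $2\pi\mathbb Z$.

With $y_k=-i(\xi-a_k)$, the symbol and its logarithm are defined by

$$
\log\sigma=V-\sum_k\big[\nu_k\log\varphi(y_k)+\bar\nu_k\log\varphi(-y_k)\big],\qquad -\log\varphi(y)=\int_{t>0}e^{-ty}\,\frac{1-\mathsf e(t)}t\,dt. \tag{2.1}
$$

In case (WH) this is (1.1). In case (T) we put $D_x=\det[\hat\sigma(p-q)]_{p,q=0}^{x-1}$, $\log\mathcal G=\hat V(0)$, $V^m=V+i\,m\cdot a$, and

$$
\mathcal C=E[V]\prod_k\mathsf B_k\,e^{\bar\nu_kV_+(a_k)+\nu_kV_-(a_k)}\prod_{k\ne l}(1-e^{ia_{kl}})^{-\bar\nu_k\nu_l}. \tag{2.2}
$$

In both cases $\mathcal D_x=D_x\mathcal G^{-x}$ is holomorphic in the exponents and in $V$. For other symbols $f$ we write $D_x[f]$ and $\mathcal D_x[f]$. The letter $C$ denotes constants independent of $x\ge2$.

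### 2.2 The coefficients

Near $y=0$ define

$$
\begin{aligned}
\log g_k(y)={}&(V_--V_+)(a_k+iy)+\nu_k\log\frac{\varphi(y)}y-\bar\nu_k\log\frac{\varphi(-y)}{-y}\\
&+\sum_{l\ne k}\big[\nu_l\log\varphi(y-ia_{kl})-\bar\nu_l\log\varphi(ia_{kl}-y)\big],
\end{aligned}
$$

and let $\ell_{k,d}$ be its $d$-th Taylor coefficient. For $V\in H^s$, the $\ell_{k,d}$ are defined through derivatives along the real axis when $d<s-1/2$. Put

$$\Lambda_{kk}(y)=\log\frac{\mathfrak s(y)}y,\qquad \Lambda_{kl}(y)=\log\frac{\mathfrak s(ia_{kl}+y)}{\mathfrak s(ia_{kl})}\quad(k\ne l).$$

Take $n$ copies of the algebra of symmetric functions, with power sums $\mathsf p_d^{(k)}$ of degree $d$ and Schur functions $s_\lambda^{(k)}$. Let

$$
\mathcal I=\exp\Big\{-\sum_k\sum_{d\ge1}\ell_{k,d}\,\mathsf p^{(k)}_d+\sum_{k,l}\sum_{d,d'\ge1}\frac{(-1)^d\Lambda_{kl}^{(d+d')}(0)}{d!\,d'!}\,\mathsf p^{(k)}_d\mathsf p^{(l)}_{d'}\Big\}.
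$$

Define a linear functional by

$$
\Big\langle\prod_ks^{(k)}_{\lambda_k}\Big\rangle=\prod_k\prod_{\square\in\lambda_k}\frac{(\mathrm c(\square)-\nu_k)(\mathrm c(\square)+\bar\nu_k)}{\mathrm h(\square)}, \tag{2.3}
$$

where $\mathrm c$ is the content (column minus row) and $\mathrm h$ is the hook length.

**Definition 2.1.** $c_j=\langle\mathcal I_j\rangle$, where $\mathcal I_j$ is the homogeneous part of $\mathcal I$ of degree $j$.

For instance, with $t_k=\nu_k\bar\nu_k$,

$$
c_1=\sum_kt_k\ell_{k,1},\qquad c_2=\frac{c_1^2}2+\sum_kt_k\Big(2\delta_k\ell_{k,2}-\frac{\ell_{k,1}^2}2+\Lambda''_{kk}(0)\Big)-\sum_{k,l}t_kt_l\Lambda_{kl}''(0). \tag{2.4}
$$

### 2.3 Determinant identity and majorization

Let $\mathcal A$ be the space with norm $\|U\|_{\mathcal A}=\|\hat U\|_{L^1}+\|U\|_{H^{1/2}}$. By Young's inequality it is a Banach algebra, up to a constant factor in the norm. Let $P_+$ and $P_-$ project on the frequencies $t\ge0$ and $t<0$. For $U\in\mathcal A$ put

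$$u=e^{U_--U_+},\qquad H_1=P_+e^{-ix\xi}uP_-,\qquad H_2=P_-e^{ix\xi}u^{-1}P_+.$$

These are Hankel operators with kernels $\hat u(x+t+t')$ and $\widehat{u^{-1}}(-x-t-t')$. Here $t,t'$ run over $\mathbb R_+$ in case (WH) and over the positive half-integers in case (T). They are Hilbert–Schmidt, because

$$
\|P_+e^{-ix\xi}fP_-\|_2^2=\int_{t>x}(t-x)|\hat f(t)|^2dt. \tag{2.5}
$$

The Geronimo–Case–Borodin–Okounkov identity [16, 4] and its continuous version [1] state that

$$
\mathcal D_x[e^U]=E[U]\det(I-H_1H_2) \tag{2.6}
$$

when $\hat U$ is smooth and compactly supported. Both sides are continuous on $\mathcal A$, so (2.6) holds for all $U\in\mathcal A$.

For $\phi\in L^1\cap L^\infty$ and $f=e^U(1+\phi)$, define

$$\mathcal D_x(U,\phi)=\begin{cases}D_x[f]\exp\big(\frac x{2\pi}\int(f-1-U)\big)&\text{(WH)},\\ D_x[f]\,e^{-x\hat U(0)}&\text{(T)}.\end{cases}$$

If $1+\phi=e^W$ with $W\in\mathcal A\cap L^1$, this equals $e^{x\hat W(0)}\mathcal D_x[e^{U+W}]$.

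**Lemma 2.2.** *If $|\phi|\le W$ with $W\in\mathcal A\cap L^1$, then $|\mathcal D_x(U,\phi)|\le e^{x\hat W(0)}E[\Re U+W]$.*

*Proof.* By continuity we may take $\hat U$ smooth and compactly supported. Let $T(f)$ be the truncated operator with symbol $f$. Then $T(f)-I$ is trace class and $\mathcal D_x(U,\phi)=e^{-x\hat U(0)}\det T(f)$.

Put $U'=\Re U+W$, so that $|f|\le e^{U'}$. By Cauchy–Schwarz, $T(f)=T(e^{U'})^{1/2}Z\,T(e^{U'})^{1/2}$ with $\|Z\|\le1$. Hence $|\det T(f)|\le\det T(e^{U'})$. Since $U'$ is real, the corresponding $u$ is unimodular, so $H_2=H_1^*$ and $\|H_1\|\le1$. Now (2.6) gives $\det T(e^{U'})\le e^{x\widehat{U'}(0)}E[U']$. ∎

### 2.4 A two-constants lemma

**Lemma 2.3.** *Let $\mathcal O\subset\mathbb C^{2n}$ be a domain containing $Q=(i[-c,c])^{2n}$, and let $\mathcal K\subset\mathcal O$ be compact. There are $\kappa\in(0,1)$ and a compact $\mathcal K'\subset\mathcal O$ such that every $f$ holomorphic on $\mathcal O$ satisfies*
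$$\sup_{\mathcal K}|f|\le\big(\sup_Q|f|\big)^{\kappa}\big(\sup_{\mathcal K'}|f|\big)^{1-\kappa}.$$

*Proof.* Apply the two-constants theorem in a slit disc to one variable after another. This gives the inequality on a small polydisc around $0$. The three-circles theorem, applied along finitely many chains of balls, carries it to $\mathcal K$. ∎

## 3 A priori estimates

Put $\|V\|_x=\|V\|_{\mathcal A}+x^{-r}\int|t|^r|\hat V(t)|dt$.

**Proposition 3.1.** *Uniformly for $\|V\|_x\le M$, the following hold.*

(i) *$|\mathcal D_x|\le Cx^{A_0}$, uniformly on compact subsets of $\Omega$ on which $2\Re\gamma_k<r+1$.*

(ii) *If all $|\Re\delta_k|\le1/2$, then $|\mathcal D_x|\le C_\varepsilon x^{\Re\theta+\varepsilon}$ for every $\varepsilon>0$.*

### 3.1 Smoothing the singularities

Fix an even $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Set

$$\psi(\xi)=\int_{t>0}e^{it\xi}\,\frac{\chi(t/x)-\mathsf e(t)}t\,dt,\qquad\psi_k=\psi(\cdot-a_k),\qquad S=\sum_k(\nu_k\psi_k+\bar\nu_k\psi_k^*).$$

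Comparison with (2.1) gives $\psi(\xi)=-\log\varphi(1/x-i\xi)+O(1)$. Together with direct estimates of the derivatives, this yields

$$
\Im\psi=O(1),\quad e^{-\Re\psi(\xi)}\asymp\min(1,|\xi|+1/x),\quad|\psi^{(d)}|\le C_dx^d\ \ (d\ge1),\quad\|\psi'\|_{L^2}^2\le Cx. \tag{3.1}
$$

For $V'$ in a bounded subset of $\mathcal A$,

$$
\log E[S+V']=\theta\log x+O(1),\qquad\log E[\Re S+V']=A_0\log x+O(1). \tag{3.2}
$$

Indeed, $t\hat S(t)$ is bounded, which controls the terms involving $V'$. The terms with $k\ne l$ are bounded by integration or summation by parts. The diagonal terms give $\nu_k\bar\nu_k\log x+O(1)$. Finally, $\Re S$ has the same form as $S$, with exponents $\Re\gamma_k\mp i\Im\delta_k$.

Let $b(\xi)=(1+x\min_k|\xi-a_k|)^{-2}$. Cauchy–Schwarz with the weight $x+t^2/x$ shows that

$$
|f|+x^{-1}|f'|\le Cb\quad\Longrightarrow\quad\|f\|_{\mathcal A}+x\|f\|_{L^1}\le C'. \tag{3.3}
$$

This applies in particular to $f=b$.

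**Lemma 3.2.** *There is $\phi$ with $|\phi|\le Cb$ and $\|\phi\|_{\mathcal A}\le C$ such that $\mathcal D_x=\mathcal D_x(S+V,\phi)$.*

*Proof.* Put $U=S+V$ and $\Theta=\log\sigma-U$. Then $\int\Theta=0$ and $\Theta=\sum_k\Theta_k(x(\xi-a_k))$, periodized in case (T). Here

$$\Theta_k=\nu_k\vartheta+\bar\nu_k\vartheta^*,\qquad \vartheta(\xi)=\int_0^\infty e^{it\xi}\,\frac{1-\chi(t)}{t}\,dt,$$

the last integral being over the half-line in both cases. The function $\vartheta$ does not depend on $x$. It is smooth away from $0$, equals $-\log(-i\xi)$ plus a smooth function near $0$, and decreases rapidly with all its derivatives. Hence, for every $P$ and every test function $f$,

$$
\Big|\int(e^\Theta-1)f\Big|\le\frac{C_P}x\sup_{\xi'}\ b(\xi')^P\sum_{d\le r}x^{-d}|f^{(d)}(\xi')|. \tag{3.4}
$$

Let $\Delta=\sigma-e^U=e^U(e^\Theta-1)$, and let $\tilde\Delta$ have Fourier transform $\chi(t/x)\hat\Delta(t)$. The determinant depends only on the frequencies $|t|\le x$, and $\int\tilde\Delta=\int\Delta$. So the claimed identity holds with $\phi=e^{-U}\tilde\Delta$.

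We have $\tilde\Delta=\Delta*k_x$, where $|k_x^{(d)}(\xi)|\le C_{d,P}\,x^{1+d}(1+x|\xi|)^{-P}$. Moreover $|U^{(d)}|\le Cx^d$ for $1\le d\le r$. By (3.1),

$$|e^{S(\xi')-S(\xi)}|+b(\xi')/b(\xi)\le C(1+x|\xi-\xi'|)^{C}.$$

Apply (3.4) to $e^Uk_x(\xi-\cdot)$ and to $e^Uk_x'(\xi-\cdot)$. This gives $|\tilde\Delta|+x^{-1}|\tilde\Delta'|\le Cb\,|e^S|$. Thus (3.3) applies to $e^{-S}\tilde\Delta$, and multiplication by $e^{-V}$ preserves the two required bounds. ∎

### 3.2 The Hankel determinant of the smoothed symbol

**Lemma 3.3.** *Let all $|\Re\delta_k|<1/2$, and let $V'$ range over a bounded subset of $\mathcal A$. For $U=S+V'$ one has $|\det(I-H_1H_2)|\le C$, locally uniformly in the exponents.*

*Proof.* Put $\mu_+=\exp\sum_k\Re\delta_k\,\psi_k$ and $\mu_-=\mu_+^*$. Write $u=\mu_-^2u_1$ and $u^{-1}=\mu_+^{-2}u_2$, and let

$$H_1'=P_+e^{-ix\xi}u_1P_-,\qquad H_2'=P_-e^{ix\xi}u_2P_+.$$

Multiplication by $\mu_\pm$ and by $\mu_\pm^{-1}$ preserves the range of $P_\pm$. Therefore $H_1=P_+\mu_-H_1'\mu_-P_-$ and $H_2=P_-\mu_+^{-1}H_2'\mu_+^{-1}P_+$. By cyclicity,

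$$\det(I-H_1H_2)=\det\big(I-H_1'\,(\mu_-P_-\mu_+^{-1})\,H_2'\,(\mu_+^{-1}P_+\mu_-)\big).$$

The two bracketed operators have the norms of $P_\mp$ on $L^2(w^{\pm1})$, where

$$w=|\mu_\pm|^2\asymp\prod_k\min(1,|\xi-a_k|+1/x)^{-2\Re\delta_k}.$$

These weights satisfy Muckenhoupt's $A_2$ condition uniformly in $x$. So the two norms are bounded, by the Hunt–Muckenhoupt–Wheeden theorem [17].

It remains to bound $\|H_1'\|_2$ and $\|H_2'\|_2$. Write $u_1=fg$ with $g=e^{V'_--V'_+}$. In $\Re\log f$ the coefficient of $\Re\psi_k$ is $\Re(\bar\nu_k-\nu_k)-2\Re\delta_k=0$. Hence (3.1) shows that $f$ is bounded and that $\|f'\|_{L^2}^2\le Cx$. By (2.5),

$$\|H_1'\|_2\le\|P_+e^{-ix\xi}fP_-\|_2\|g\|_\infty+\|f\|_\infty\|P_+gP_-\|_2\le Cx^{-1/2}\|f'\|_{L^2}+C\le C.$$

The same argument applies to $H_2'$. ∎

### 3.3 Proof of Proposition 3.1

With $\phi$ from Lemma 3.2, consider the entire function $F(z)=\mathcal D_x(S+V,z\phi)$. Lemma 2.2 with $W=C|z|b$, together with (3.2) and (3.3), gives

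$$|F(z)|\le C_Tx^{A_0}\qquad(|z|\le T).$$

Since $F(1)=\mathcal D_x$, this proves (i).

Suppose that all $|\Re\delta_k|<1/2$. There is $c\in(0,1)$, independent of $x$, such that for $|z|\le c$ we have $1+z\phi=e^W$ with $\|W\|_{\mathcal A}+x\|W\|_{L^1}\le C$. Then (2.6), (3.2) and Lemma 3.3 give $|F(z)|\le Cx^{\Re\theta}$ for $|z|\le c$. By the three-circles theorem,

$$|F(1)|\le C'_T\,x^{\Re\theta+(A_0-\Re\theta)\log(1/c)/\log(T/c)}.$$

Taking $T$ large proves (ii) in this case, locally uniformly in the exponents.

In the boundary case, consider $x^{-\theta}\mathcal D_x$ at the exponents $(\gamma,z\delta)$ as a function of $z$. It is polynomially bounded for $|z|\le2$. It is $O(x^\varepsilon)$ on $[0,1-c']$ for all $c',\varepsilon>0$. The harmonic measure of this slit in the disc, seen from $z=1$, tends to $1$ as $c'\to0$. The two-constants theorem now gives (ii). ∎

## 4 The expansion for small imaginary exponents

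Fix $s>1/2$, $\beta\in(0,1)$ and $M$, and put $R=x^\beta$. Let $\mathcal V_x$ be the set of $V$ with

$$\int(1+|t|)^{2s}e^{2|t|/R}|\hat V(t)|^2dt\le M^2.$$

On $\mathcal V_x$ the norm $\|V\|_x$ is bounded for every $r$, and $V_\pm$ are holomorphic and uniformly bounded in $|\Im\xi|\le1/R$. Let $\varrho=1/(4R)$. For large $x$, the functions $\log g_k$ are then uniformly bounded on $|y|\le4\varrho$.

Let $Q=(i[-c,c])^{2n}$, where $c$ is small in terms of $M$, $s$ and the $a_k$. Let $\Omega'$ be the domain obtained from $\Omega$ by removing the points at which some $\nu_k$ or $\bar\nu_k$ is a positive integer.

### 4.1 The model operator

For small imaginary $\nu,\bar\nu$ and $\eta\ge0$ put

$$\omega_1^\eta(v)=-\frac{\sin\pi\nu}\pi\,(v-\eta)^\nu(v+\eta)^{-\bar\nu}e^{-v}\,\mathbf 1_{v>\eta},$$

and define $\omega_2^\eta$ by exchanging $\nu$ and $\bar\nu$. Square roots are taken factor by factor. Let $J$ be the operator on $L^2(\mathbb R_+)$ with kernel $1/(v+v')$, which has norm $\pi$. Set

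$$L^\eta=\begin{pmatrix}0&\sqrt{\omega_1^\eta}\,J\sqrt{\omega_2^\eta}\\ \sqrt{\omega_2^\eta}\,J\sqrt{\omega_1^\eta}&0\end{pmatrix},\qquad\|L^\eta\|\le\tfrac12.$$

Write $1/(v+v')=\int_0^\infty e^{-t(v+v')}dt$. This shows that $L^\eta$ is trace class for $\eta>0$. It also shows that cutting off the weights at $v=T\geq1$ changes $L^\eta$ by $O(e^{-T/2})$ in trace norm, uniformly in $\eta$.

Let $e_{\alpha,p}$ be the vector $\sqrt{\omega^\eta_\alpha}\,v^p$ placed in component $\alpha\in\{1,2\}$. With the bilinear pairing, define

$$M^{\alpha\alpha'}_{pq}(\eta)=\big(e_{\alpha,p},(I-L^\eta)^{-1}e_{\alpha',q}\big).$$

By strong convergence of the resolvents, $M^{\alpha\alpha'}_{pq}(\eta)\to M^{\alpha\alpha'}_{pq}:=M^{\alpha\alpha'}_{pq}(0)$ as $\eta\to0$. The following lemma is proved in the appendix.

**Lemma 4.1.** *Every $M^{\alpha\alpha'}_{pq}$ extends holomorphically to all $\nu,\bar\nu\notin\{1,2,\dots\}$, and*
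$$
-M^{21}_{pq}=\frac{(-\nu)_{p+1}(\bar\nu)_{p+1}(1+\nu)_q(1-\bar\nu)_q}{p!\,q!\,(p+q+1)}. \tag{4.1}
$$

### 4.2 Coupling the singularities

An index $k$ on a model quantity refers to the exponents $\nu_k,\bar\nu_k$. Put $h=1/x$ and $\zeta_k=e^{ia_kx}x^{-2\delta_k}$. Let $\mathbf L$ be the operator on $2n$ copies of $L^2(\mathbb R_+)$ whose non-zero blocks have the kernels

$$
\begin{aligned}
\mathbf L_{(k,1),(l,2)}(v,v')&=\sqrt{\omega_{1,k}(v)}\ \frac{\zeta_l}{\zeta_k}\,\frac{h\,g_k(-hv)/g_l(hv')}{\mathfrak s(hv+hv'+ia_{kl})}\ \sqrt{\omega_{2,l}(v')},\\
\mathbf L_{(l,2),(k,1)}(v',v)&=\sqrt{\omega_{2,l}(v')}\ \frac h{\mathfrak s(hv+hv'+ia_{kl})}\ \sqrt{\omega_{1,k}(v)}.
\end{aligned} \tag{4.2}
$$

The weights will be specified, and cut off, at each use. The function

$$X_{kl}(v,v')=\frac{g_k(-v)/g_l(v')}{\mathfrak s(v+v'+ia_{kl})}-\frac{\mathbf 1_{k=l}}{v+v'}$$

is holomorphic and $O(1/\varrho)$ for $|v|,|v'|\le2\varrho$. So is the function $Y_{kl}$ obtained by replacing all $g_k$ by $1$. Their Taylor coefficients therefore satisfy

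$$
|X_{kl}^{pq}|+|Y_{kl}^{pq}|\le C(2\varrho)^{-p-q-1}. \tag{4.3}
$$

Define matrices indexed by the triples $\iota=(k,\alpha,p)$. The matrix $\mathcal M$ is block diagonal in $k$, with blocks $M^{\alpha\alpha'}_{pq,k}$. The non-zero entries of $\mathcal B$ are

$$\mathcal B_{(k,1,p),(l,2,q)}=\zeta_k^{-1}\zeta_l\,h^{p+q+1}X^{pq}_{kl},\qquad\mathcal B_{(l,2,q),(k,1,p)}=h^{p+q+1}Y^{pq}_{kl}.$$

Taylor expansion of (4.2) gives

$$
\mathbf L=\bigoplus_kL_k+\sum_{\iota,\iota'}\mathcal B_{\iota\iota'}\,e_\iota\otimes e_{\iota'}. \tag{4.4}
$$

**Lemma 4.2.** *Treat $h$ and the $\zeta_k$ as independent variables. As a formal series in $h$,*
$$\det(I-\mathcal M\mathcal B)=\sum_{m\in\mathcal Z}\ \sum_{j\ge|m|^2}f_{m,j}\,\zeta^mh^j.$$
*The $f_{m,j}$ are holomorphic on $\Omega'$. They are $O(R^j)$, locally uniformly on $\Omega'$ and uniformly on $\mathcal V_x$. Moreover $f_{0,j}=c_j$.*

*Proof.* Expand in minors:

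$$\det(I-\mathcal M\mathcal B)=\sum_{|\mathsf I|=|\mathsf J|}(-1)^{|\mathsf I|}\det\mathcal M_{\mathsf J\mathsf I}\det\mathcal B_{\mathsf I\mathsf J}.$$

Let $I_{k\alpha}$ and $J_{k\alpha}$ count the indices $(k,\alpha,\cdot)$ in $\mathsf I$ and $\mathsf J$. A non-zero term carries $\zeta^m$ with $m_k=J_{k2}-I_{k1}$, and $\sum m_k=0$. Since $\mathcal M$ is block diagonal, also $m_k=I_{k2}-J_{k1}$. The order of this term in $h$ is

$$j=\sum_{\mathsf I}(p+\tfrac12)+\sum_{\mathsf J}(p+\tfrac12)\ge\tfrac12\sum_k(I_{k1}^2+J_{k2}^2+I_{k2}^2+J_{k1}^2)\ge|m|^2.$$

Only finitely many terms have a given order. Holomorphy and the bound follow from Lemma 4.1 and (4.3).

It suffices to prove $f_{0,j}=c_j$ on $Q$. Restrict the weights $\omega^0_{\alpha,k}$ to $[1/T,T]$, and mark the resulting objects by $T$. For small complex $h$, the kernel (4.2) is bounded and holomorphic in $h$. By (4.4), the Taylor series of $\det(I-\mathbf L)/\prod_k\det(I-L^T_k)$ is $\det(I-\mathcal M^T\mathcal B)$.

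We compute the same quantity from the Fredholm series, which converges uniformly by Hadamard's inequality. Its constant term in $\zeta$ comes from configurations with equally many points $v_i$ and $v_i'$ at each label $k$. Give these points the positions $y=-hv_i$, $y=hv'_i$ and the charges $-1$, $+1$, respectively.

By Cauchy's determinant formula, which holds for both choices of $\mathfrak s$, two points with labels $k,l$ and positions $y,y'$ contribute $\mathfrak s(ia_{kl}+y'-y)^{\pm2}$. The sign is the product of their charges. Each label is neutral, so the constants $\mathfrak s(ia_{kl})$ and $g_k(0)$ cancel. What remains is the product of the squared rational Cauchy determinants of the separate labels, multiplied by $\mathcal I$ evaluated at

$$\mathsf p^{(k)}_d=h^d\Big(\sum_iv_i'^{\,d}-\sum_i(-v_i)^d\Big).$$

Therefore $f^T_{0,j}=\langle\mathcal I_j\rangle^T$, where $\langle\cdot\rangle^T$ is the tensor product over $k$ of the functionals

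$$\langle P\rangle^T=\frac1{\det(I-L^T)}\sum_{N\ge0}\frac{(-1)^N}{N!^2}\int P\,\det\Big[\frac1{v_i+v'_{i'}}\Big]^2\prod_{i=1}^N\omega_1(v_i)\,\omega_2(v_i')\,dv_i\,dv_i',$$

with $P$ evaluated at $h=1$.

To evaluate $\langle\cdot\rangle^T$, apply this identity with $n=1$, $\mathfrak s(y)=y$ and $g(y)=\exp(-\sum_dw_dy^d/d)$, where finitely many $w_d$ are arbitrary. Then $Y=0$. We use the Cauchy identity, the generating function of hook Schur functions, and Giambelli's formula [21, I.3–I.4]. The first two give

$$\mathcal I=\sum_\lambda s_\lambda(w)\,s_\lambda,\qquad X(v,v')=\sum_{p,q}s_{(p|q)}(w)\,v'^pv^q.$$

Write $\lambda=(p_1,p_2,\dots|q_1,q_2,\dots)$ in Frobenius notation. Cauchy–Binet and Giambelli's formula give

$$\det(I-\mathcal M^T\mathcal B)=\sum_\lambda h^{|\lambda|}s_\lambda(w)\det\big[-M^{21,T}_{p_iq_{i'}}\big].$$

Hence $\langle s_\lambda\rangle^T=\det[-M^{21,T}_{p_iq_{i'}}]$.

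Let $T\to\infty$. Then $\mathcal M^T\to\mathcal M$ entrywise, again by strong convergence. The numerator in (4.1) is the product of $(\mathrm c-\nu)(\mathrm c+\bar\nu)$ over the hook $(p|q)$, and

$$\det\Big[\frac1{p_i!\,q_{i'}!\,(p_i+q_{i'}+1)}\Big]=\prod_{\square\in\lambda}\frac1{\mathrm h(\square)}.$$

So $\langle\cdot\rangle^T$ tends to (2.3). ∎

### 4.3 Asymptotics of the determinant

**Proposition 4.3.** *For every $N$, uniformly on $Q$ and for $V\in\mathcal V_x$,*
$$
\mathcal D_x=\mathcal C\,x^\theta\Big\{\sum_{j<N}\ \sum_{|m|^2\le j}f_{m,j}\,\zeta^mx^{-j}+O\big((R/x)^N\big)\Big\}. \tag{4.5}
$$

*Proof.* For $0<\epsilon<\varrho/2$, define $\sigma_\epsilon$ by replacing $\pm y_k$ with $\epsilon\pm y_k$ in (2.1). At fixed $x$, dominated convergence gives $\mathcal D_x[\sigma_\epsilon]\to\mathcal D_x$ as $\epsilon\to0$. Inserting the integral (2.1) in the definition of $E$ gives

$$
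E[\log\sigma_\epsilon]=(1+o(1))\,\mathcal C\prod_k(2\epsilon)^{-\nu_k\bar\nu_k}\,\mathsf B_k^{-1}. \tag{4.6}
$$

We apply (2.6) to $U=\log\sigma_\epsilon\in\mathcal A$. All $O$-estimates below are uniform in $\epsilon$.

*Step 1: contour deformation.* At $\xi=a_k+iy$ we have $u=(\epsilon+y)^{\nu_k}(\epsilon-y)^{-\bar\nu_k}g_k^\epsilon(y)$. The function $g_k^\epsilon$ obeys the same bounds as $g_k$ and tends to it.

For $t>0$, move the contours defining $\hat u(t)$ and $\widehat{u^{-1}}(-t)$ to $\Im\xi=-\varrho$ and $\Im\xi=\varrho$, respectively. The exponents are imaginary, so $u^{\pm1}-1$ are uniformly bounded in $L^2$ on these lines. The two transforms thus equal $h_\alpha(t)+e^{-\varrho t}r_\alpha(t)$, for $\alpha=1,2$, with $\|r_\alpha\|_{L^2}\le C$. The contributions of the cuts are

$$
\begin{aligned}
h_1(t)&=-\sum_k\frac{\sin\pi\nu_k}\pi\int_\epsilon^\varrho(v-\epsilon)^{\nu_k}(v+\epsilon)^{-\bar\nu_k}g_k^\epsilon(-v)\,e^{-(v+ia_k)t}dv,\\
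h_2(t)&=-\sum_k\frac{\sin\pi\bar\nu_k}\pi\int_\epsilon^\varrho(v-\epsilon)^{\bar\nu_k}(v+\epsilon)^{-\nu_k}g_k^\epsilon(v)^{-1}e^{-(v-ia_k)t}dv.
\end{aligned}
$$

Split $H_\alpha=H_\alpha^0+H_\alpha^1$ accordingly. Since $|h_\alpha(t)|\le Cc/t$, Hilbert's inequality gives $\|H_\alpha^0\|\le1/2$ when $c$ is small. In addition,

$$\|H^0_\alpha(1+t)^{-1}\|_2\le C,\qquad\|(1+t)H^1_\alpha\|_2\le C\varrho^{-3/2}e^{-\varrho x},$$

and the same holds for the transposes. Hence $H_1H_2-H_1^0H_2^0$ is $O(x^{-\infty})$ in trace norm, and

$$\det(I-H_1H_2)=\det(I-H_1^0H_2^0)\,\big(1+O(x^{-\infty})\big).$$

*Step 2: reduction to a finite determinant.* The integral of $e^{-ty}$ over $\mathbb R_+$, or its sum over the positive half-integers, is $1/\mathfrak s(y)$. Use cyclicity of the determinant and rescale $v\mapsto v/x$. This gives $\det(I-H_1^0H_2^0)=\det(I-\mathbf L)$, where $\mathbf L$ is (4.2) with the functions $g_k^\epsilon$ and the weights $\omega^\eta_{\alpha,k}$, $\eta=\epsilon x$, cut off at $v=\varrho x$.

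With this cutoff, $\|e_{\alpha,p}\|\le C_N(\varrho x)^{p-p_0}$ whenever $0\le p_0\le\min(p,N)$. Also $|\zeta_k|=1$ on $Q$. By (4.3), the terms of (4.4) with $\max(p,q)\ge N$ therefore have total trace norm at most

$$C_N\sum_{p,q}(2\varrho x)^{-p-q-1}(\varrho x)^{p+q-N}=O\big((R/x)^{N}\big).$$

In the finitely many remaining terms, and in $\bigoplus L_k^\eta$, removing the cutoff costs $O(x^{-\infty})$ in trace norm. Consequently

$$\det(I-H_1H_2)=\prod_k\det(I-L_k^\eta)\,\Big\{\det(I-\mathcal M(\eta)\mathcal B^\epsilon)_{p,q<N}+O\big((R/x)^N\big)\Big\}.$$

*Step 3: removal of the regularization.* Put $Z_k(\eta)=(2\eta)^{-\nu_k\bar\nu_k}\det(I-L_k^\eta)$. By (4.6) and Lemma 4.2, as $\epsilon\to0$ at fixed $x$,

$$
\mathcal D_x+o(1)=(1+o(1))\,\mathcal Cx^\theta\prod_k\frac{Z_k(\eta)}{\mathsf B_k}\Big\{\sum_{j<N}\sum_mf_{m,j}\zeta^mx^{-j}+O\big((R/x)^N\big)+o(1)\Big\}. \tag{4.7}
$$

It remains to show that $Z_k(\eta)\to\mathsf B_k$ as $\eta\to0$. The function $Z_k$ depends only on $\eta,\nu_k,\bar\nu_k$. We may therefore use (4.7) in case (T) with $n=N=1$ and $V=0$. There, the exact formula of Böttcher and Silbermann [8] reads

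$$D_x=\mathsf B\,\frac{G(1+x)\,G(1+x-\nu-\bar\nu)}{G(1+x-\nu)\,G(1+x-\bar\nu)}\sim\mathsf B\,x^{\nu\bar\nu}.$$

By (4.7), $Z(\eta)$ stays bounded as $\eta\to0$, and each of its limit points equals $D_xx^{-\nu\bar\nu}(1+O(R/x))$ for every large $x$. Letting $x\to\infty$ shows that the only limit point is $\mathsf B$. ∎

## 5 Asymptotics for general exponents

### 5.1 Continuation and periodicity

**Proposition 5.1.** *Let $\mathcal K\subset\Omega$ be compact and $P>0$. For every sufficiently large $N$, uniformly on $\mathcal K$ and for $V\in\mathcal V_x$ with $\hat V$ of compact support,*
$$
\mathcal D_x=\sum_{|m|^2+j<N}e^{ix\,m\cdot a}\,\mathcal C_m\,c_{m,j}\,x^{\theta_m-j}+O(x^{-P}). \tag{5.1}
$$

*Proof.* We first continue (4.5) to $\Omega'$. For $V\in\mathcal V_x$ put

$$\mathcal R_N=\mathcal D_x-\mathcal Cx^\theta\sum_{j<N}\sum_mf_{m,j}\zeta^mx^{-j}.$$

This function is holomorphic on $\Omega'$. On a compact set, Lemma 4.2 bounds the term with indices $(m,j)$ by

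$$C_N\,x^{B(1+|m|)-(1-\beta)|m|^2},$$

where $B$ depends only on the set. Together with Proposition 3.1(i), this gives $|\mathcal R_N|\le C_Nx^{A'}$ with $A'$ *independent of $N$*. On $Q$, Proposition 4.3 gives $|\mathcal R_N|\le C_Nx^{B-(1-\beta)N}$. By Lemma 2.3, on any compact subset of $\Omega'$ we have $\mathcal R_N=O(x^{-P})$ once $N$ is large enough.

Now fix $V$ with $\hat V$ of compact support, and fix $m\in\mathcal Z$. The difference $V^m-V$ is constant in case (T) and has an exponentially decaying Fourier transform in case (WH). So $V$ and $V^m$ both lie in $\mathcal V_x$ for large $x$ and a suitable $M$.

Choose exponents in $\Omega$ such that no $\nu_k$ or $\bar\nu_k$ is an integer, and such that $2m'\cdot\Re\delta\notin\mathbb Z$ for all non-zero $m'\in\mathcal Z$. The first part of the proof gives two complete asymptotic expansions of the same function $D_x\mathcal G^{-x}$, one for each of the two representations. Both are series in the functions

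$$e^{ix\,m'\cdot a}\,x^{\theta-2m'\cdot\delta-j'},\qquad m'\in\mathcal Z,\quad j'\in\mathbb Z.$$

The real parts of these exponents are pairwise distinct, and only finitely many terms of either series lie above any given order. So the coefficients of the two series agree.

We have $\theta_m=\theta-2m\cdot\delta-|m|^2$. Thus the term $(m,j+|m|^2)$ of the first expansion corresponds to the term $(0,j)$ of the second. Since the latter is given by Lemma 4.2, we obtain

$$
\mathcal C\,f_{m,\,j+|m|^2}=\mathcal C_m\,c_{m,j}. \tag{5.2}
$$

The chosen exponents are dense, so (5.2) holds on all of $\Omega'$. Hence $\mathcal R_N$ is exactly the remainder in (5.1).

The terms of (5.1) are holomorphic on $\Omega$, and each is $O(x^{A_0}(R/x)^j)$ locally uniformly. A second application of Lemma 2.3, now on $\Omega$, finishes the proof. ∎

### 5.2 Proof of Theorem 1.1

Choose $\tau<\tau'<s-1/2$, then $\beta<1$ and $\varepsilon>0$ with $\beta\tau'>\tau+\varepsilon$. Write $V=V_0+V_1$, where $\hat V_0=\hat V\,\mathbf 1_{|t|\le R}$. Then $V_0\in\mathcal V_x$. Since $s>r+1/2$ and $R\le x$, Cauchy–Schwarz gives $\|V_1\|_x\le CR^{-\tau'}$.

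Consider $\mathcal D_x$ for the regular part $V_0+zV_1$. It is entire in $z$, and by Proposition 3.1 it is $O(x^{A+\varepsilon})$ for $|z|\le R^{\tau'}$. By Schwarz's lemma, its values at $z=0$ and $z=1$ differ by

$$O(x^{A+\varepsilon}R^{-\tau'})=O(x^{A-\tau}).$$

Apply Proposition 5.1 to $V_0$ with $P>\tau-A$. Take $N$ so large that (5.1) contains all the terms of (1.3). It remains to compare the coefficients for $V_0$ and for $V$.

Since $\int(1+|t|)^{\tau'}|\hat V|<\infty$, in each representation we have

$$\mathcal C_m[V]-\mathcal C_m[V_0]=O(R^{-\tau'}),\qquad\ell_{k,d}[V_0]=O(R^{\max(d-\tau',0)}),$$

$$\ell_{k,d}[V]-\ell_{k,d}[V_0]=O(R^{d-\tau'})\qquad(d<\tau').$$

The coefficient $c_{m,j}$ is a polynomial in the $\ell_{k,d}$ of weighted degree at most $j$, where $\ell_{k,d}$ has weight $d$. So for $j\ge\tau'$ the product $\mathcal C_mc_{m,j}[V_0]$ is $O(R^{j-\tau'})$. For $j<\tau'$ it differs from $\mathcal C_mc_{m,j}[V]$ by $O(R^{j-\tau'})$.

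In both cases the resulting error is

$$O(x^{\Re\theta_m-j}R^{j-\tau'})=O(x^AR^{-\tau'})=O(x^{A-\tau}).$$

Discarding the remaining terms with $\Re\theta_m-j\le A-\tau$ gives (1.3). ∎

## 6 Toeplitz determinants

Sections 2–5 also cover case (T), and so they prove the following.

**Theorem 6.1.** *Let $(\nu,\bar\nu)\in\Omega$, let $V\in H^s(\mathbb R/2\pi\mathbb Z)$ with $s>r+1/2$, and let*
$$\sigma(\xi)=e^{V(\xi)}\prod_{k=1}^n\big(1-e^{i(\xi-a_k)}\big)^{-\nu_k}\big(1-e^{-i(\xi-a_k)}\big)^{-\bar\nu_k}.$$
*Then the $x\times x$ Toeplitz determinant of $\sigma$ satisfies all the conclusions of Theorem 1.1 and Corollary 1.2, with $\mathcal G=e^{\hat V(0)}$ and $\mathcal C$ given by (2.2).*

For smooth $V$ this is Conjecture 7.1 of [20], with its coefficients identified in Definition 2.1. Taking two pure jumps gives the periodic expansions conjectured for the discrete and continuous sine kernels in [18, 19].

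The theorem also lowers the smoothness needed for the leading term. In [12], the Fisher–Hartwig formula is proved for $\Re\gamma_k<1/2$, $\|\delta\|=\max_{k,l}\Re(\delta_k-\delta_l)<1$ and $\mathcal C\neq0$, under the assumption

$$\sum_t|t|^s|\hat V(t)|<\infty,\qquad s>\frac{1+\Sigma}{1-\|\delta\|},\qquad\Sigma=\sum_k\big[(\Im\gamma_k)^2+(\Re\delta_k)^2\big].$$

Since $A_0-\Re\theta=\Sigma$, Theorem 6.1 needs only $V\in H^s$ with $s>\frac12+\Sigma$. When all $|\Re\delta_k|\le1/2$, it needs only $s>1/2$.

As a check, take $n=1$, $V=0$ and $\nu=\bar\nu=-1$. Then (2.3) vanishes unless $|\lambda|\le1$, and only $c_0$ and $c_1$ survive. On the circle the expansion is $x+1$, which is the exact determinant for the symbol $|1-e^{i\xi}|^2$. On the line it gives $\det(I+K)\sim e^{-x}(1+x/2)$, which is the exact determinant for $K(t)=-e^{-|t|}/2$.

## 7 Conclusion

We have obtained the complete Fisher–Hartwig expansion on the line and on the circle, for every value of the exponents at which the symbol is defined. It is periodic in the jump exponents, and all its coefficients are explicit. For integrable singularities with $|\Re\delta_k|\le1/2$, the Sobolev condition for the leading term is optimal. We do not claim that it is optimal for larger $|\Re\delta_k|$. The points $a_k$ have been kept fixed, and merging singularities are not treated.

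## Appendix A. Moments of the model resolvent

We prove Lemma 4.1. Take $\eta=0$ and $\nu,\bar\nu$ small, imaginary and non-zero; the case of a vanishing exponent follows by continuity. The vector $(I-L^0)^{-1}e_{1,q}$ equals $(\sqrt{\omega_1}\phi_1,\sqrt{\omega_2}\phi_2)$, where

$$
\phi_1-J(\omega_2\phi_2)=v^q,\qquad\phi_2-J(\omega_1\phi_1)=0. \tag{A.1}
$$

Thus $M^{\alpha1}_{pq}=\int v^p\omega_\alpha\phi_\alpha$. We also have $M^{\alpha\alpha'}_{pq}=M^{\alpha'\alpha}_{qp}$, and exchanging the indices $1,2$ amounts to exchanging $\nu,\bar\nu$.

Let $\Psi$ be Tricomi's confluent hypergeometric function, and put

$$\Phi_{a,b}(v)=v^a\Psi(a,1+a-b;v)=\Phi_{b,a}(v),\qquad \mathsf w_{a,b}(v)=v^{a+b-2}e^{-v}\Phi_{1-a,1-b}(v).$$

For $\Re a,\Re b>0$, the classical integrals [23, §§13.4, 13.10] give

$$\int_0^\infty v^p\,\mathsf w_{a,b}\,dv=\frac{\Gamma(a+p)\Gamma(b+p)}{p!},\qquad J\mathsf w_{a,b}=\Gamma(a)\Gamma(b)\,\frac{\Phi_{a,b}(v)}v.$$

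Since $J(vf)=\int f-v\,Jf$, it follows that $J(v\mathsf w_{a,b})=\Gamma(a)\Gamma(b)(1-\Phi_{a,b})$. This identity, and the moment formula for $p\ge1$, extend analytically to $\Re a,\Re b>-1$.

Now take

$$\phi_1=\Phi_{-\nu,\bar\nu},\qquad\phi_2=\frac{\Gamma(1-\bar\nu)}{\Gamma(-\nu)}\,\frac{\Phi_{1+\nu,1-\bar\nu}(v)}v.$$

These functions are at most logarithmic at $0$ and bounded at infinity. The reflection formula gives

$$\omega_1\phi_1=\frac{\mathsf w_{1+\nu,1-\bar\nu}}{\Gamma(-\nu)\Gamma(1+\nu)},\qquad\omega_2\phi_2=-\frac{v\,\mathsf w_{-\nu,\bar\nu}}{\Gamma(-\nu)\Gamma(\bar\nu)}.$$

So they solve (A.1) with $q=0$, and

$$
M^{11}_{p0}=\frac{\Gamma(1-\bar\nu)}{\Gamma(-\nu)}\,\frac{(1+\nu)_p(1-\bar\nu)_p}{p!},\qquad M^{21}_{p0}=-\frac{(-\nu)_{p+1}(\bar\nu)_{p+1}}{(p+1)!}. \tag{A.2}
$$

If $(\phi_1,\phi_2)$ solves (A.1), then $(v\phi_1,-v\phi_2)$ solves the same system with right-hand side $(v^{q+1}+M^{21}_{0q},\,-M^{11}_{0q})$. Taking moments gives

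$$
\begin{aligned}
M^{11}_{p+1,q}-M^{11}_{p,q+1}&=M^{21}_{0q}M^{11}_{p0}-M^{11}_{0q}M^{12}_{p0},\\
-M^{21}_{p+1,q}-M^{21}_{p,q+1}&=M^{21}_{0q}M^{21}_{p0}-M^{11}_{0q}M^{22}_{p0}.
\end{aligned} \tag{A.3}
$$

By induction on $q$ and the two symmetries, every moment is a polynomial in the quantities (A.2) and their images under $\nu\leftrightarrow\bar\nu$. This proves the holomorphic extension.

Finally, (4.1) agrees with (A.2) at $q=0$. Insert (4.1) on the left of the second line of (A.3), and (A.2) on the right. Both sides become

$$\frac{(-\nu)_{p+1}(\bar\nu)_{p+1}(1+\nu)_q(1-\bar\nu)_q}{p!\,q!}\Big(1-\frac{\nu\bar\nu}{(p+1)(q+1)}\Big).$$

Hence (4.1) holds for all $q$. ∎
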